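\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\home}{\mathsf{home}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\prv}{\mathsf{prev}}
\newcommand{\Locate}{\textsc{Locate}}
\newcommand{\Estimate}{\textsc{Estimate}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\up}[1]{\lceil #1\rceil_j}

\title{Approximate Distances in Planar Digraphs\\ in Linear Space and Constant Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

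\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we construct a $(1+\eps)$-approximate distance oracle with $O(n)$ words of space and $O(1)$ worst-case query time for $n$-vertex planar \emph{digraphs} whose edge weights are non-negative integers that fit in a machine word. Le and Wulff-Nilsen (FOCS 2021) achieved these bounds for undirected planar graphs and left the directed case open, even for unit weights. Their oracle for digraphs has $o(n\log(nN))$ space, where $N$ is the ratio of the largest to the smallest positive weight, and the $O(\log\log(nN))$ query time of Thorup (JACM 2004).

We also improve the bounds for undirected planar graphs with arbitrary weights. We obtain $O(n)$ space and $O(1)$ query time with constants \emph{independent of $\eps$}, for all $\eps\ge(\log n)^{-\gamma}$, where $\gamma>0$ is an absolute constant.
\end{abstract}

{\small\setcounter{tocdepth}{2}\tableofcontents}

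\section{Introduction}

A \emph{$(1+\eps)$-approximate distance oracle} for a graph $G$ receives two vertices $u,v$ and reports a number between $d_G(u,v)$ and $(1+\eps)d_G(u,v)$. On a tree, linear space and constant query time suffice even for exact answers. Le and Wulff-Nilsen~\cite{LW21} asked how far this extends to planar graphs, with or without approximation and with or without edge directions. We study the following case of their question.

\begin{question}\label{q:main}
For fixed $\eps>0$, do planar digraphs have $(1+\eps)$-approximate distance oracles with linear space and constant query time?
\end{question}

For undirected planar graphs, Thorup~\cite{Tho04} and Klein~\cite{Kle02} obtained $O(n\log(n)/\eps)$ space and $O(1/\eps)$ query time. The main theorem of~\cite{LW21} removes the logarithm: the space is $O(n\eps^{-2})$ and the query time is $O(\eps^{-2})$.

Much less is known for digraphs. Let $N$ be the ratio of the largest to the smallest positive edge weight. Thorup's directed oracle has $O(n\log(n)\log(nN)/\eps)$ space and $O(\log\log(nN)+1/\eps)$ query time. For fixed $\eps$ and $k$, Le and Wulff-Nilsen reduced the space to $O(n\log(nN)\log^{(k)}(n)/\log\log\log(nN))$ and kept the query time. As far as we know, neither bound has been improved since, and constant query time was not known even with $n\,\poly(\log n)$ space and unit weights. We improve both bounds at once. Throughout, $w\ge\log n$ is the word size.

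\begin{theorem}\label{thm:main}
There is an absolute constant $\gamma>0$ with the following property. For every $n$-vertex planar digraph with non-negative edge weights and every $\eps\in[w^{-\gamma},1]$, there is a $(1+\eps)$-approximate distance oracle with
\[
O\!\left(n+\frac{n\log(nN)}{w^{1+\gamma}}\right)\text{ space}\qquad\text{and}\qquad O\!\left(\frac1\eps+\frac{\log\log(nN)}{\log w}\right)\text{ worst-case query time.}
\]
In particular, if $\log N=O(w^{1+\gamma})$, the space is $O(n)$ and the query time is $O(1/\eps)$. The construction is deterministic and takes time polynomial in $n$, $w$ and $\log N$.
\end{theorem}

Integer weights that fit in a word have $\log N\le w$. If in addition $\eps<w^{-\gamma}$, then Thorup's oracle already has $n\eps^{-O(1)}$ space and $O(1/\eps)$ query time. This answers Question~\ref{q:main} for such weights, including the unweighted case singled out in~\cite{LW21}.

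\begin{corollary}\label{cor:main}
For every fixed $\eps>0$, every planar digraph whose edge weights are non-negative integers that fit in a word has a $(1+\eps)$-approximate distance oracle with $O(n)$ space and $O(1)$ query time.
\end{corollary}

For $w=\Theta(\log n)$ this is optimal, because reachability alone requires $\Omega(n\log n)$ bits~\cite{HRT15}. In undirected graphs, the same construction removes $\eps$ from both bounds and needs no assumption on $N$.

\begin{theorem}\label{thm:undirected}
Every $n$-vertex undirected planar graph with non-negative edge weights has a $(1+w^{-\gamma})$-approximate distance oracle with $O(n)$ space and $O(1)$ query time. The hidden constants are absolute.
\end{theorem}

We leave two things open. For digraphs whose weights have a much wider range, such as floating-point numbers with $w$-bit exponents, Theorem~\ref{thm:main} improves the known bounds for fixed $\eps$ but does not settle Question~\ref{q:main}. Also, our preprocessing time is polynomial, like that of the directed oracle of~\cite{LW21}, whereas their undirected oracle is built in near-linear time.

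\paragraph{Model of computation.} As in~\cite{LW21}, we use the word RAM with arithmetic, comparisons, shifts and bitwise operations. A word can hold any address. Space is counted in words unless we say bits. We assume that $w$ exceeds a suitable absolute constant, since otherwise $n$ is bounded.

\subsection{Techniques}

Thorup builds one structure for each distance scale and runs a binary search over the scales. We instead test $s=w^{\Theta(1)}$ scales at once. The obstacle is that different scales use different separators. We show that one system of separators serves all scales from $\alpha$ upwards, provided that $u$ and $v$ are joined by a zigzag of $O(1)$ directed paths of length at most $\alpha$. Consider a directed path in such a separator. As the scale grows, the first vertex on it that $u$ reaches moves backwards, and the last vertex that reaches $v$ moves forwards. The search over scales thus becomes a search for the place where two monotone sequences cross. We do this in constant time, although the two sequences are preprocessed separately.

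For linear space, no vertex may store its own portals. As in~\cite{LW21}, we use nested $r$-divisions and compact tables for small pieces. We show that a piece of size $r$ needs only about $r^{3/4}$ \emph{hubs}, grouped along directed paths so that each vertex uses $O(1)$ of the groups. A vertex does not even store which groups it uses; it recomputes them during the query.

The layered spanning trees and the use of portals on directed paths are due to Thorup~\cite{Tho04}. Sparse covers and edge contraction were used for planar oracles in~\cite{KST13,LW21}. Other borrowed ideas are credited where they appear.

\subsection{Related Work}

\paragraph{Planar digraphs.} Holm, Rotenberg and Thorup~\cite{HRT15} gave a reachability oracle with linear space and constant query time. Corollary~\ref{cor:main} attains these two bounds for approximate distances. Exact distances can be reported in $\log^{2+o(1)}n$ time with $n^{1+o(1)}$ space~\cite{CGL23}, and Mozes and Prigan~\cite{MP26} recently achieved $n^{1+o(1)}$ construction time.

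\paragraph{The dependence on $\eps$ in undirected graphs.} Kawarabayashi, Klein and Sommer~\cite{KKS11} obtained $O(n)$ space with $O(\eps^{-2}\log^2n)$ query time. Gu and Xu~\cite{GX19} obtained $O(1)$ query time with $O(n\log n(\eps^{-1}\log n+2^{O(1/\eps)}))$ space. Le~\cite{Le23} obtained $O(n\log n(\eps^{-o(1)}+\log^*n))$ space and $\log^{2+o(1)}(1/\eps)$ query time, which also covers values of $\eps$ below our range. Tree covers~\cite{CCL23} give $n\,\poly(1/\eps)$ space and $\poly(1/\eps)$ query time.

\section{Proof Overview}\label{sec:overview}

Let $s$ be the least power of two that is at least $2^{13}w^\gamma$, and put $r_1=s^{2c}$ and $r_2=w^{2c}$. The absolute constant $c$ is fixed in Section~\ref{sec:structure}, and $\gamma$ is then chosen small enough. Since $w$ is large, a quantity that is $O(\log w)$ is at most $s$.

A \emph{window} is a sequence of $s$ scales $\alpha_j=2^{a+j\Delta}$, $j\in[s]$, where $a$ is an integer and $\Delta\ge1$ is a power of two. Most of the paper proves the following theorem.

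\begin{theorem}\label{thm:window}
A planar digraph $G$ with $n\ge r_1$ vertices has a base structure of $O(n)$ words and, for each window, a further structure of $O(n/s)$ bits, which together support two queries.
\begin{itemize}[noitemsep]
\item $\Locate(u,v)$ takes $O(1)$ time and returns $i\in[s]\cup\{\infty\}$. If $i$ is finite, then $d_G(u,v)\le24\alpha_i$. If $d_G(u,v)\le\alpha_j$, then $i\le j$.
\item $\Estimate(u,v,j,\eps')$, for a power of two $\eps'\in[1/s,1]$, takes $O(1/\eps')$ time and returns a value that is at least $d_G(u,v)$. If $d_G(u,v)\le\alpha_j$, the value is at most $d_G(u,v)+22\eps'\alpha_j$.
\end{itemize}
\end{theorem}

\paragraph{Step 1: Crossings.} Section~\ref{sec:cross} shows how to compare a non-increasing and a non-decreasing sequence, term by term, in constant time.

\paragraph{Step 2: Clusters.} Section~\ref{sec:clusters} partitions the graph into clusters in which all vertices are joined by short zigzags. It shows how to find a sufficiently small scale at which $u$ and $v$ share a cluster, and it limits the number of boundary vertices that a cluster must serve.

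\paragraph{Step 3: Routes.} Section~\ref{sec:window} reduces a query to $O(1)$ \emph{routes}, each consisting of five directed paths, and proves Theorem~\ref{thm:window}.

\medskip
Theorem~\ref{thm:main} follows by an $s$-ary search over the scales (Section~\ref{sec:final}). Section~\ref{sec:undirected} proves Theorem~\ref{thm:undirected}.

\section{Preliminaries}\label{sec:prelim}

Let $H$ be a planar digraph with $m\le n$ vertices. We write $d=d_H$, and $d(S,y)=\min_{x\in S}d(x,y)$ for a set $S$; we define $d(y,S)$ likewise. Connectivity refers to the underlying undirected graph.

\paragraph{Nested $r$-divisions.} An $r$-division of a planar graph with $n\ge r$ vertices consists of $O(n/r)$ subgraphs, called \emph{pieces}, that cover the vertices and partition the edges. Each piece $P$ has $O(r)$ vertices. Its \emph{boundary} $\partial P$, the set of its vertices that lie in another piece, has size $O(\sqrt r)$. If $n\ge r_2$, there is an $r_1$-division that refines an $r_2$-division~\cite{Fre87,KMS13}.

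\paragraph{The alternation metric.} Join $x$ and $y$ by an edge if $d(x,y)\le\alpha$ or $d(y,x)\le\alpha$, and let $\delta_\alpha$ be the hop distance in the resulting graph. Every $\delta_\alpha$-ball is connected in $H$, because each vertex of a directed path of length at most $\alpha$ is joined to both ends. Given a window, we write $\delta_j=\delta_{\alpha_j}$ and $\Ball_j(z,\rho)=\{y:\delta_j(z,y)\le\rho\}$. These balls grow with $j$.

\paragraph{Layered decompositions.} Fix a center $o$ and radii $\beta_1,\dots,\beta_k$. Let $S_0=\{o\}$. Let $S_t=\{y:d(S_{t-1},y)\le\beta_t\}$ for odd $t$, and $S_t=\{y:d(y,S_{t-1})\le\beta_t\}$ for even $t$. Thus an odd and an even step of radius $\alpha$ together absorb all $\delta_\alpha$-neighbors of the current set. Attach the \emph{layer} $S_t\setminus S_{t-1}$ to $S_{t-1}$ by a shortest-path forest, directed away from $S_{t-1}$ for odd $t$ and towards it for even $t$. Extend the resulting tree on $S_k$ to a spanning tree of a triangulation of $H$, rooted at $o$.

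Take the faces of the triangulation as \emph{nodes}, and join two nodes if they share a non-tree edge. The \emph{bag} of a node is the union of the root paths of its three corners. This is a tree decomposition $\md$ of maximum degree three (see~\cite{Epp99}). In particular:
\begin{quote}
(S) A connected set that meets the bags of $f$ and $f'$ meets the bag of every node on the path between $f$ and $f'$.
\end{quote}
For each vertex $x$, fix a node $\home(x)$ whose bag contains it.

A root path meets each layer in a directed path, possibly empty. So the part of a bag inside $S_k$ is covered by at most $3(k+1)$ such paths, counting $\{o\}$; we call them the \emph{dipaths} of the bag. The \emph{height} $h(y)$ of a vertex on a dipath is the length of the dipath up to $y$. In layer $t$ we have $h(y)\le\beta_t$, and $h(y)\le d(S_{t-1},y)$ if $t$ is odd.

In the centroid decomposition of $\md$, every node has $O(\log m)$ \emph{centroid ancestors}, including itself. The deepest common centroid ancestor of two nodes lies on the path between them. Label each node by its path in the centroid tree, using $O(\log m)$ bits. Two labels give the depth of that ancestor in $O(1)$ time.

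\paragraph{Word operations.} We use the technique of Fredman and Willard~\cite{FW93}, which also finds the most significant bit of a word in constant time.

\begin{lemma}\label{lm:word}
With $O(1)$ precomputed words, each of the following takes $O(1)$ time.
\begin{enumerate}[noitemsep,label=(\alph*)]
\item Evaluating a fixed constant-depth circuit with unbounded fan-in and at most $w^{1/3}$ inputs and gates.
\item Comparing all pairs from two lists of $k$ numbers of $\lambda$ bits, if $k^2(\lambda+k^2)\le w/4$. Each list is laid out in advance, independently of the other.
\end{enumerate}
\end{lemma}
\begin{proof}
Split at most half a word into fields, each at least as long as the number of fields and each with a spare top bit. One subtraction compares all fields with those of a second word, and one multiplication moves the resulting bits to consecutive positions~\cite{FW93}. For (b), repeat each entry of the first list $k$ times, and repeat the whole second list $k$ times. For (a), use NOR gates and proceed by depth. Copy the bits computed so far into one field per gate by a multiplication. Mask each field with the inputs of its gate, compare the fields with zero, and collect the results.
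\end{proof}

A \emph{micro-operation} is a function computed by a constant-depth circuit of size $\poly(s)$. Such circuits can index arrays of $\poly(s)$ bits, add and compare $O(1)$ numbers, quantify over $\poly(s)$ values, and select the first value that satisfies such a condition. We use a fixed number of micro-operations, and the degrees of their size bounds do not depend on $\gamma$. For small $\gamma$, each therefore takes $O(1)$ time.

\section{Finding a Crossing in Constant Time}\label{sec:cross}

In this section, a \emph{key} is an integer of $\ell=O(w)$ bits. The next lemma adapts the blind search of fusion trees and Patricia tries~\cite{FW93,FG99} to two independent tries.

\begin{lemma}\label{lm:sets}
Let $\ma$ be a set of even keys and $\mb$ a set of odd keys, each of size at most $k=2s^2$. Each set can be preprocessed on its own into $\poly(s,\ell)$ bits so that the following holds. Given the ranks, packed in a word, of keys $a_1\ge\dots\ge a_t$ in $\ma$ and $b_1\le\dots\le b_t$ in $\mb$, where $t\le s$, we can compute $\{j:a_j<b_j\}$ in $O(1)$ time.
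\end{lemma}
\begin{proof}
Write each key as $k^3$ digits of $\lambda=\lceil\ell/k^3\rceil$ bits, most significant first, and consider the trie of $\ma$. A digit value is \emph{branching} if it labels an edge out of a node with at least two children. There are at most $2k$ branching values. At most $k^4$ digit values occur in $\ma$, so the product of their pairwise differences is below $2^{\lambda k^8}$. Hence they are distinct modulo some prime $p_\ma$ among the first $\lambda k^8$ primes. We store:
\begin{itemize}[noitemsep]
\item the keys, the index of $p_\ma$, and the position of the first differing digit of every two keys;
\item for each of the first $\lambda k^8$ primes, the residues of all digits of all keys;
\item the list of branching values and, for each digit of each key, its index in that list, if any;
\item for each position, the list of the digits of all keys at that position.
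\end{itemize}
We do the same for $\mb$. Lemma~\ref{lm:word}(b) applies to the lists in the last two items, since $4k^2(\lambda+4k^2)=O(w/k+k^4)$.

Let $e(j)$ be the first position at which $a_j$ and $b_j$ differ. Call a position \emph{certified} for $j$ if the digits of $a_j$ and $b_j$ there differ modulo $p_\ma$, or differ modulo $p_\mb$, or are distinct and both branching in their own sets. Let $\mu(j)\ge e(j)$ be the first certified position, or $\infty$ if there is none. One list comparison and one micro-operation find an index $i$ that maximizes $\mu$.

We claim that $i$ also maximizes $e$. Suppose that $e(j)>e(i)$. Before position $e(i)$, the keys $a_i,b_i$ have a common prefix, and so do $a_j,b_j$. One sequence is non-increasing and the other is non-decreasing, so these two prefixes are equal. At position $e(i)$, let $x\ne y$ be the digits of $a_i,b_i$, and let $z$ be the common digit of $a_j,b_j$. If $x=z$, then $x$ and $y$ both occur in $\mb$, so they differ modulo $p_\mb$. If $y=z$, they differ modulo $p_\ma$. Otherwise, both are branching. In every case $\mu(i)=e(i)<e(j)\le\mu(j)$, a contradiction.

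Now read $a_i$ and $b_i$ and compute $e(i)$. Let $I$ be the set of all $j$ such that $a_j$ agrees with $a_i$, and $b_j$ agrees with $b_i$, before position $e(i)$. A micro-operation computes $I$. For $j\in I$, the claim gives $e(j)=e(i)$, so comparing the two lists for that position decides all these indices. For $j\notin I$, monotonicity of the prefixes gives $a_j>b_j$ if $j<i$, and $a_j<b_j$ if $j>i$.
\end{proof}

Our sequences will be drawn from tables that are too wide for Lemma~\ref{lm:sets}.

\begin{lemma}\label{lm:tables}
Let $\tA$ and $\tB$ be tables of even and odd keys, respectively, with $s$ rows and $w^{O(1)}$ columns. Suppose that all rows are non-decreasing, the columns of $\tA$ are non-increasing, and the columns of $\tB$ are non-decreasing. Each table can be preprocessed on its own into $\poly(s,\ell)$ bits per column so that, given packed column indices $x_1\ge\dots\ge x_s$ and $y_1\le\dots\le y_s$, we can compute $\{j:\tA[j,x_j]<\tB[j,y_j]\}$ in $O(1)$ time.
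\end{lemma}
\begin{proof}
Build a balanced $s$-ary tree of intervals over the columns of each table. It has depth $O(1)$. Regard a leaf as its own only child. At each node, take the at most $2s^2$ entries in the first and last columns of its children. Preprocess them by Lemma~\ref{lm:sets} and store their ranks.

The query maintains a node $X$ for $\tA$, a node $Y$ for $\tB$, and a set $J$ of undecided indices, with $x_j\in X$ and $y_j\in Y$ for all $j\in J$. It starts at the roots with $J=[s]$. For $j\in J$, let $a_j^-\le a_j^+$ be the entries of row $j$ at the two ends of the child of $X$ containing $x_j$. Define $b_j^-\le b_j^+$ in the same way. The sequences $a^\pm$ are non-increasing and the sequences $b^\pm$ are non-decreasing. Two applications of Lemma~\ref{lm:sets} find all $j$ with $a_j^+<b_j^-$ or $a_j^->b_j^+$. These indices are decided and leave $J$. If $X$ and $Y$ are both leaves, $J$ is now empty.

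Let $j<j'$ remain in $J$. We cannot have both $a_{j'}^+\le a_j^-$ and $b_j^+\le b_{j'}^-$, since then
\[
a_{j'}^+\le a_j^-<b_j^+\le b_{j'}^-<a_{j'}^+ .
\]
The first condition holds if $X$ is a leaf or if $j,j'$ use different children of $X$. The second holds in the same cases for $Y$. So if one node is a leaf, all of $J$ uses a single child of the other. If neither is a leaf and two indices use different children of $X$, they use the same child of $Y$. Every other index differs from one of them in its child of $X$, so it uses that child of $Y$ too. Hence we can always descend in one of the trees, and the query ends after $O(1)$ rounds.
\end{proof}

\section{Clusters in the Alternation Metric}\label{sec:clusters}

\subsection{Partitions}

The following lemma is the chopping argument of Klein, Plotkin and Rao~\cite{KPR93}. Lee~\cite{Lee17} and Davies~\cite{Dav25} proved related statements for string graphs. We include a proof of the form that we need.

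\begin{lemma}\label{lm:partition}
For all $\alpha>0$ and integers $\rho\ge1$, $W\ge2$, there are $W^3$ partitions of $V(H)$ into parts of $\delta_\alpha$-diameter at most $120\rho W$, such that each $\delta_\alpha$-ball of radius $\rho$ is cut by at most $3W^2$ of them.
\end{lemma}
\begin{proof}
Call a connected subset of such a ball a \emph{string}. Ignore directions, and delete every edge whose two ends do not form a string. For a connected induced subgraph $F$, let $\sigma_F$ be the hop distance in the graph that joins two vertices if they share a string contained in $F$.

Fix $(b_0,b_1,b_2)\in[W]^3$ and start from the connected components. In round $k=0,1,2$, choose a root in each current part $F_k$, and let \emph{depth} mean $\sigma_{F_k}$-distance from it. Split $F_k$ into the bands of depths $[D,D+W)$ with $D\equiv b_k\pmod W$. The components of the bands are the new parts. The depths in a string inside $F_k$ differ by at most one, so at most one value of $b_k$ cuts it. This gives the bound $3W^2$.

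Consider nested parts $F_0\supseteq\dots\supseteq F_3$. It suffices to show that $F_3$ has $\sigma_{F_0}$-diameter less than $60W$. Otherwise, since $F_3$ is connected, it contains vertices $v_1,v_2,v_3$ at pairwise distance at least $30W$. We build a $K_{3,3}$ minor.

From a vertex of depth $t>0$ in $F_k$, we can walk inside one string, through vertices of depth $t$, to a vertex of depth $t-1$. Repeating such steps gives a \emph{descending path} to the root. Let $[D_k,D_k+W)$ be the band containing $F_{k+1}$, and let $C_k$ be the set of vertices of $F_k$ of depth at most $D_k-3W$. These sets are connected and pairwise disjoint.

Put a marker on each $v_a$. For $k=2,1,0$, follow a descending path of $F_k$ from each marker until just before it enters $C_k$. Call this path a \emph{tail} of round $k$, and move the marker to a vertex of the tail of depth $D_k-W-1$. A tail has at most $4W$ steps. Hence the markers are at least $14W$ apart at the start of each round, which gives $D_k\ge6W$ and $C_k\ne\emptyset$. The three tails of a marker form a connected set within distance $12W$ of $v_a$. These three sets are therefore disjoint, and each is adjacent to $C_0,C_1,C_2$.

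It remains to check that a tail of round $k$ avoids every $C_{k'}$. This is clear for $k'\le k$. If $k<2$, the tail starts in $F_{k+1}$, stays there for at most $W$ steps, and never returns. In $F_{k+1}$, its vertices thus have depths in $[D_{k+1}-2W-1,\,D_{k+1}-1]$. So it avoids both $C_{k+1}$ and $F_{k+2}$. We have a $K_{3,3}$ minor, contradicting planarity.
\end{proof}

Fix a window for the rest of this section and for Section~\ref{sec:window}. For each $i\in[s]$, apply Lemma~\ref{lm:partition} with $\alpha=\alpha_i$, $\rho=43$ and $W=4$. The parts of these $64$ partitions are the \emph{clusters of index $i$}. Every $\Ball_i(z,43)$ lies in one of them, and they have $\delta_i$-diameter at most a constant $R$.

For a cluster $K$ of index $i$, let $\md(K)$ be the layered decomposition of $H$ with a center in $K$, whose radii are $2R$ copies of $\alpha_i$ followed by $2\alpha_s$. Each bag has $O(1)$ dipaths. Since $K\subseteq S_{2R}$ and the last layer is odd, $\md(K)$ serves all scales from $\alpha_i$ upwards:
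\begin{quote}
(H) If $j\ge i$ and $d(K,y)\le2\alpha_j$, then $y$ lies on a dipath of every bag that contains it, and $h(y)\le2\alpha_j$ on every dipath through $y$.
\end{quote}

\subsection{Finding a starting scale}

The first half of the next proof follows the Ramsey-type oracle of Mendel and Naor~\cite{MN07}.

\begin{lemma}\label{lm:start}
For $Z\subseteq V(H)$, there is a structure of $|Z|\,\poly(s,\log m)$ bits that, given $z,z'\in Z$, returns $i\in[s]\cup\{\infty\}$ in $O(1)$ time. If $i$ is finite, then $\delta_i(z,z')\le11$. If $\delta_j(z,z')\le3$, then $i\le j$.
\end{lemma}
\begin{proof}
At each scale, apply Lemma~\ref{lm:partition} with $\rho=3$ and $W=4s$, and number the partitions by $b\in[W^3]$. Let $\mathcal P_{b,k}$ be the common refinement of the $b$th partitions at the scales $\alpha_k,\dots,\alpha_s$. For fixed $b$ these form a hierarchy, and we store a lowest common ancestor structure~\cite{BF00} for its restriction to $Z$. As $3W^2s<W^3$, each $z\in Z$ can store a value $b(z)$ such that, for every $k$, partition $b(z)$ at scale $\alpha_k$ does not cut $\Ball_k(z,3)$. Since the balls grow with $k$, $\mathcal P_{b(z),k}$ does not cut $\Ball_k(z,3)$ either.

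A part $\Lambda$ of $\mathcal P_{b,k}$ has $\delta_k$-diameter at most $R'=O(s)$. Take a layered decomposition with a center in $\Lambda$, whose radii are $2R'$ copies of $\alpha_k$ followed by six copies of each of $\alpha_k,\dots,\alpha_s$ in turn. Call the first vertices of the $O(s)$ dipaths of a bag its \emph{anchors}. For each centroid ancestor $g$ of $\home(z)$, a vertex $z\in Z\cap\Lambda$ stores:
\begin{itemize}[noitemsep]
\item the least index $i$ such that $\delta_i(z,a)\le4$ for some anchor $a$ of $g$, and this anchor;
\item for every anchor $a$ of $g$, the least index $i$ such that $\delta_i(z,a)\le7$.
\end{itemize}
It also stores the label of $\home(z)$. Missing indices are $\infty$.

A query finds the least $k$ such that $z,z'$ lie in the same part $\Lambda$ of $\mathcal P_{b(z),k}$, and returns $\infty$ if there is none. Let $g$ be the deepest common centroid ancestor of their homes. Let $i'$ and $a$ be the index and anchor in the first item for $z'$, and let $i''$ be the index that $z$ stores for $a$ in the second item. We return $i=\max(i',i'')$. If it is finite, $\delta_i(z,z')\le4+7$.

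Suppose that $\delta_j(z,z')\le3$. Then $k\le j$. The set $\Ball_j(z',3)$ is connected and contains $z$ and $z'$, so by (S) it contains a vertex $y$ of the bag of $g$. By the choice of radii, $y$ lies in a layer of radius at most $\alpha_j$ (or is the center). So $y$ is within $\delta_j$-distance $1$ of an anchor, and $i'\le j$. Consequently $\delta_j(z,a)\le3+4$ and $i''\le j$.
\end{proof}

\subsection{Choosing terminals}

A piece may meet many clusters, so we cannot prepare each cluster for paths through every boundary vertex. A ball-growing argument in the spirit of~\cite{AP90} shows that this is unnecessary.

\begin{lemma}\label{lm:terminals}
Let $Y\subseteq V(H)$ and $|Y|<q^5$. We can give each $z\in Y$ six integers, called \emph{checkpoints}, and each cluster $K$ a set $T(K,Y)\subseteq Y$ of at most $5q|K\cap Y|$ \emph{terminals}, with the following property. Suppose that $K$ has index $i\le j\le s$, that $\Ball_i(z,30)\subseteq K$, and that $z$ has no checkpoint in $(i,j]$. Then $Y\cap\Ball_j(z,2)\subseteq T(K,Y)$.
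\end{lemma}
\begin{proof}
Let $\rho_0=0$ and $\rho_{t+1}=2\rho_t+2$, so that $\rho_4=30$. For $0\le t\le5$, the checkpoint $\kappa_t(z)$ is the least $k\in[s]$ with $|Y\cap\Ball_k(z,\rho_t)|\ge q^t$, or $s+1$ if there is none. Thus $\kappa_0(z)=1$ and $\kappa_5(z)=s+1$. For $0\le t\le4$, let $Y_t$ consist of the $z\in Y$ with $\Ball_i(z,30)\subseteq K$ and $\kappa_t(z)\le i<\kappa_{t+1}(z)$. Define
\[
T(K,Y)=\bigcup_{t=0}^4\ \bigcup_{z\in Y_t}Y\cap\Ball_{\kappa_{t+1}(z)-1}(z,2).
\]
A vertex $z$ as in the statement lies in some $Y_t$, and then $\kappa_{t+1}(z)>j$. This proves the inclusion.

To bound the size, scan $Y_t$ in non-increasing order of $\kappa_{t+1}$. Keep $z$ if $\Ball_i(z,\rho_t)$ is disjoint from the corresponding balls of the vertices kept earlier. Each such ball has at least $q^t$ vertices of $K\cap Y$, so at most $|K\cap Y|/q^t$ vertices are kept. Every $z\in Y_t$ has a kept vertex $z^*$ with $\delta_i(z,z^*)\le2\rho_t$ and $\kappa_{t+1}(z^*)\ge\kappa_{t+1}(z)>i$. The contribution of $z$ therefore lies in $Y\cap\Ball_{\kappa_{t+1}(z^*)-1}(z^*,\rho_{t+1})$, which has fewer than $q^{t+1}$ elements. So each $t$ contributes at most $q|K\cap Y|$ terminals.
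\end{proof}

\section{An Oracle for a Window of Scales}\label{sec:window}

Put $\eta_j=\alpha_j/s$. Let $\Theta_j$ be the set of multiples of $\eta_j$ in $[-4\alpha_j,4\alpha_j]$, and let $\Theta=\bigcup_j\Theta_j$, so that $|\Theta|=O(s^2)$. We write $\up{x}$ for the least element of $\Theta_j$ that is at least $x$, or $\infty$ if there is none.

\subsection{Stations}

A \emph{station} at a node $g$ of $\md(K)$ is a non-empty subset of a dipath of the bag of $g$, with the order and the heights of that dipath. Its vertices are called \emph{hubs}.

\begin{lemma}\label{lm:stations}
Let $K$ be a cluster of index $i$, let $T,U\subseteq V(H)$, and let $|T|<q^5$ with $q\ge2$. There is a family of \emph{out-stations} and \emph{in-stations} with $O(s^2q|T|)$ hubs in total, all in $U$, and an assignment of $O(1)$ of these stations to each node $f$ of $\md(K)$, such that the following holds. Let $x$ be in the bag of $f$, let $t\in T$, and let $j\ge i$. Let $\pi$ be a directed path of length $|\pi|\le2\alpha_j$, all of whose vertices $y$ satisfy $y\in U$ and $d(K,y)\le2\alpha_j$.
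\begin{enumerate}[noitemsep,label=(\alph*)]
\item If $\pi$ goes from $x$ to $t$, an out-station assigned to $f$ has a hub $y$ with $d(x,y)+d(y,t)\le|\pi|+\eta_j$.
\item If $\pi$ goes from $t$ to $x$, an in-station assigned to $f$ has a hub $y$ with $d(t,y)+d(y,x)\le|\pi|+\eta_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a subtree $X$ of $\md(K)$, let $T_X$ be the set of vertices of $T$ whose homes are in $X$. Starting from the whole tree, split each subtree with $T_X\ne\emptyset$ as follows. Root it. As long as possible, mark and cut off a lowest node whose remaining subtree holds at least $|T_X|/q$ vertices of $T_X$. Then close the marked set under lowest common ancestors. At most $2q$ nodes are marked. Each component of the unmarked nodes holds fewer than $|T_X|/q$ vertices of $T_X$ and is adjacent to at most two marked nodes. Create a pair $(g,T_X)$ for each marked node $g$, and recurse on the components. There are at most five levels, so the sets in all the pairs have total size at most $10q|T|$.

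When $X\ni f$ is split, assign to $f$ the pair $(f,T_X)$ if $f$ is marked, and otherwise the pairs of the marked nodes adjacent to its component. Thus $f$ receives at most ten pairs. For $t\in T$, consider the last subtree $X$ containing both $f$ and $\home(t)$. It gives a pair $(g,T_X)$ assigned to $f$ such that $t\in T_X$ and $g$ lies on the path between $f$ and $\home(t)$.

Each pair $(g,T_X)$ yields two stations on each dipath $Q$ of the bag of $g$. For all $t\in T_X$ and $\theta\in\Theta$, the out-station contains the last $y\in Q\cap U$ with $h(y)+d(y,t)\le\theta$. The in-station contains the first $y\in Q\cap U$ with $d(t,y)-h(y)\le\theta$. We omit vertices that do not exist and stations that are empty. A node is assigned the stations of its pairs. The counts follow.

Given $f$, $t$ and $\pi$, take the pair $(g,T_X)$ above. By (S) and (H), $\pi$ contains a vertex $y_0$ on a dipath $Q$ of the bag of $g$, with $h(y_0)\le2\alpha_j$. In case (a), let $y$ be the hub for $t$ and $\theta=\up{h(y_0)+d(y_0,t)}$. It does not precede $y_0$, so
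\[
d(x,y)+d(y,t)\le d(x,y_0)+h(y)-h(y_0)+d(y,t)\le d(x,y_0)-h(y_0)+\theta\le|\pi|+\eta_j .
\]
In case (b), take $\theta=\up{d(t,y_0)-h(y_0)}$. The hub $y$ does not follow $y_0$, so $d(t,y)+d(y,x)\le\theta+h(y_0)+d(y_0,x)\le|\pi|+\eta_j$.
\end{proof}

For $x$ and $y$ on given stations or dipaths, define the \emph{reduced distance}
\[
\hat d(x,y)=h(x)+d(x,y)-h(y).
\]
The query vertices $u,v$ are given height $0$. Reduced distances then add up to the true length along any sequence from $u$ to $v$. Moving $x$ backwards or $y$ forwards along its dipath does not increase $\hat d(x,y)$.

Identify the vertices of a station or dipath $Q$ with their positions $1,\dots,|Q|$, and put
\[
\nxt_Q(x,\theta)=\min\{p\in Q:\hat d(x,p)\le\theta\},\qquad \prv_Q(y,\theta)=\max\{p\in Q:\hat d(p,y)\le\theta\}.
\]
If the set is empty, or if the first argument is itself a dummy, we use the dummy positions $|Q|+1$ and $0$, respectively. Both functions are non-decreasing in the first argument. In $\theta$, $\nxt$ is non-increasing and $\prv$ is non-decreasing.

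\subsection{The data structure}\label{sec:structure}

Suppose that $H$ is divided into \emph{small} pieces with $O(r_1)$ vertices and $O(\sqrt{r_1})$ boundary vertices. Suppose that these refine a division into \emph{large} pieces with $O(r)$ vertices and $O(\sqrt r)$ boundary vertices, where $(s\log m)^c\le r\le r_2$. The two divisions may coincide. Call $(u,v)$ \emph{far} if some shortest $u$-to-$v$ path in $H$ contains a boundary vertex of a large piece. We first implement \Locate\ and \Estimate\ for $H$, with the guarantees that assume $d(u,v)\le\alpha_j$ restricted to far pairs.

\paragraph{The base structure.} Each vertex $u$ stores a small piece $\tau(u)$ containing it, its local name there, and the large piece $P(u)\supseteq\tau(u)$. It stores the vertices $z_1(u)\in\partial\tau(u)$ and $z_2(u)\in\partial P(u)$ that minimize $d(u,\cdot)$, and the vertices $z_1'(u),z_2'(u)$ of these sets that minimize $d(\cdot,u)$. It also stores the binary logarithms of these four distances, rounded up.

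For each small piece $\tau$, sort the distances $d(x,y)$ and $d_\tau(x,y)$ over all $x,y\in V(\tau)$ into one list, and store only the rank of each. This takes $O(r_1^2\log r_1)$ bits. The base structure thus has $O(1)$ words per vertex and per piece.

\paragraph{Terminals and stations.} For each piece, apply Lemma~\ref{lm:terminals} to its boundary $Y$, with $q=r_1^{1/8}$ for a small piece and $q=r^{1/8}$ for a large one. For every cluster $K$ that meets $Y$, apply Lemma~\ref{lm:stations} to $T(K,Y)$. We take $U=V(\tau)$ for a small piece $\tau$, and $U=V(H)$ for a large piece.

Consider an out-station for $(K,\tau)$ at a node $g$, and let $P\supseteq\tau$ be the large piece. Its \emph{parents} are the $O(1)$ out-stations for $(K,P)$ assigned to $g$. Parents of in-stations are defined in the same way.

\paragraph{The record of a small piece $\tau$.} It contains:
\begin{itemize}[noitemsep]
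\item for each $\theta\in\Theta$, the number of distances in the sorted list of $\tau$ that are at most $\theta$;
\item for each $z\in\partial\tau$, its checkpoints and, for each of the $64s$ partitions, a pointer to the data of the cluster containing $z$;
\item for each cluster $K$ that meets $\partial\tau$, its terminals $t$ and its stations, using local names, together with $\up{d(K,t)}$ and $\up{h(x)}$ for all terminals $t$, hubs $x$ and $j\in[s]$;
\item for each out-station, pointers to its parents $A$ and the values $\nxt_A(x,\theta)$ for all its hubs $x$ and all $\theta\in\Theta$; for each in-station, the same with $\prv$.
\end{itemize}
From the first item and the stored ranks, a micro-operation computes $\up{d(x,y)}$ and $\up{d_\tau(x,y)}$ for all $x,y\in V(\tau)$ and all $j$.

\paragraph{The record of a large piece $P$.} It contains:
\begin{itemize}[noitemsep]
\item for each $z\in\partial P$, its checkpoints and, for each $i$, the number of a partition into clusters of index $i$ that does not cut $\Ball_i(z,43)$;
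\item for each station, the label of its node;
\item for each out-station and each dipath $Q$ in the bag of a centroid ancestor of its node, the values $\nxt_Q(x,\theta)$ for all its hubs $x$ and all $\theta\in\Theta$, and the structure of Lemma~\ref{lm:tables} for $\tA[j,x]=2\,\nxt_Q(x,4\alpha_j)$;
\item for each in-station, the same with $\prv_Q$ and $\tB[j,y]=2\,\prv_Q(y,4\alpha_j)+1$.
\end{itemize}
The tables $\tA$ and $\tB$ include a column for the dummy position. The values of each $\nxt_Q$ or $\prv_Q$ table are stored as ranks in a sorted list of the positions that occur in it, so each takes $O(\log w)$ bits.

Finally, we store the structure of Lemma~\ref{lm:start} for the set of all boundary vertices of large pieces.

\paragraph{Bounding space.} Every vertex lies in $64s$ clusters. By Lemmas~\ref{lm:terminals} and~\ref{lm:stations}, a large piece has $O(s^3q^2\sqrt r)=O(s^3r^{3/4})$ hubs, terminals and boundary vertices in total. Each accounts for $O((s\log m)^{c_0})$ bits, including the structure of Lemma~\ref{lm:start}, where $c_0$ depends on neither $c$ nor $\gamma$. A small piece has $O(s^3r_1^{3/4})$ such objects. Each accounts for only $O(s^{c_0})$ bits, since all names and pointers in its record are local to $\tau$ or $P$. Set $c=4c_0+16$. Then a window costs $O(r/s)$ bits per large piece and $O(r_1/s)$ bits per small piece. We pad the records to these lengths, so their offsets do not depend on the window and can be kept in the base structure. The record of a small piece has $\poly(s)$ bits, so a micro-operation can read all of it.

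\subsection{Finding routes}

A \emph{route} for $(u,v)$ is a sequence $(A_1,A_2,Q,B_2,B_1)$ in one decomposition $\md(K)$. Here $A_1$ is an out-station of $\tau(u)$ with parent $A_2$, and $B_1$ is an in-station of $\tau(v)$ with parent $B_2$. The dipath $Q$ belongs to the deepest common centroid ancestor of the nodes of $A_2$ and $B_2$.

The route is \emph{$j$-good} if it has vertices $x_1\in A_1$, $x_2\in A_2$, $p\in Q$, $y_2\in B_2$ and $y_1\in B_1$, all of height at most $2\alpha_j$, with
\begin{equation}\label{eq:good}
d(u,x_1)+d(x_1,x_2)+d(x_2,p)+d(p,y_2)+d(y_2,y_1)+d(y_1,v)\le d(u,v)+10\eta_j .
\end{equation}
If $d(u,v)\le\alpha_j$, the right side is at most $2\alpha_j$, so the six reduced distances lie in $[-2\alpha_j,4\alpha_j]$.

\begin{lemma}\label{lm:routes}
Given $(u,v)$, we can list $O(1)$ routes in $O(1)$ time. If $(u,v)$ is far, then for every $j$ with $d(u,v)\le\alpha_j$, one of them is $j$-good.
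\end{lemma}
\begin{proof}
Write $z_k=z_k(u)$ and $z_k'=z_k'(v)$ for $k=1,2$. Let $i_0\in[s]$ be the least index that is at least the answer of Lemma~\ref{lm:start} for $(z_2,z_2')$ and satisfies $d(u,z_k),d(z_k',v)\le\alpha_{i_0}$ for $k=1,2$. If there is none, we list nothing. The \emph{candidates} are $i_0$ and the checkpoints of these four vertices, in their respective pieces, that lie in $(i_0,s]$.

For each candidate $i$, the record of $P(u)$ names a partition with a cluster $K\supseteq\Ball_i(z_2,43)$. All of $u,v,z_1,z_1',z_2'$ are within $\delta_i$-distance $13$ of $z_2$. Hence $K$ contains them, together with their balls of radius $30$. The pointers of $z_1$ and $z_1'$ lead to the data of $K$ in $\tau(u)$ and $\tau(v)$.

Write $\tau=\tau(u)$. Call a set of out-stations for $(K,\tau)$ \emph{valid} if the following holds. For every $j\ge i$ and every $t\in T(K,\partial\tau)$ with $d(K,t)\le\alpha_j$ and $d_\tau(u,t)\le\alpha_j$, some station in the set has a hub $x$ with
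\[
\up{d(u,x)}+\up{d(x,t)}\le\up{d_\tau(u,t)}+3\eta_j .
\]
Since $u\in K$, Lemma~\ref{lm:stations}(a) shows that the stations assigned to $\home(u)$ are valid. Their number is bounded by an absolute constant. There are $\poly(s)$ sets of at most that size, and validity depends only on the data of $\tau$ and the local name of $u$. So one micro-operation finds a valid set of constant size.

For $v$ we use in-stations for $(K,\tau(v))$. We keep the condition $d(K,t)\le\alpha_j$ and reverse the other distances. Every vertex $y$ on a path of length at most $\alpha_j$ from such a terminal has $d(K,y)\le2\alpha_j$, so Lemma~\ref{lm:stations}(b) provides a valid set. We list all routes whose stations $A_1$ and $B_1$ lie in the two sets found.

Now let $\pi$ be a shortest path witnessing that $(u,v)$ is far, and let $d(u,v)\le\alpha_j$. Let $a_1,b_1$ be its first and last boundary vertices of small pieces, and $a_2,b_2$ its first and last boundary vertices of large pieces. They occur in the order $a_1,a_2,b_2,b_1$, possibly with coincidences. They lie in $\partial\tau(u),\partial P(u),\partial P(v),\partial\tau(v)$, respectively. Moreover, $\pi[u,a_1]\subseteq\tau(u)$ and $\pi[b_1,v]\subseteq\tau(v)$. It follows that $d(u,z_k),d(z_k',v)\le\alpha_j$ and $\delta_j(z_2,z_2')\le3$, so $i_0\le j$.

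Take the largest candidate $i\le j$ and its cluster $K$. None of the four vertices $z_k,z_k'$ has a checkpoint in $(i,j]$. We have $\delta_j(z_k,a_k)\le2$ through $u$, and $\delta_j(z_k',b_k)\le2$ through $v$. By Lemma~\ref{lm:terminals}, $a_1,a_2,b_2,b_1$ are terminals of $K$ in their pieces. All four are within distance $\alpha_j$ from $u\in K$.

Validity gives a hub $x_1$ with $d(u,x_1)+d(x_1,a_1)\le d(u,a_1)+4\eta_j$. The same inequality then holds with $a_2$ in place of $a_1$. So a shortest path from $x_1$ to $a_2$ stays within distance $2\alpha_j$ from $u$. Apply Lemma~\ref{lm:stations}(a) to this path, at the node of the station of $x_1$. It gives a hub $x_2$ on a parent with
\[
d(u,x_1)+d(x_1,x_2)+d(x_2,a_2)\le d(u,a_2)+5\eta_j .
\]
Likewise, validity gives $y_1$ with $d(b_2,y_1)+d(y_1,v)\le d(b_2,v)+4\eta_j$. A shortest path from $b_2$ to $y_1$ stays within distance $d(u,v)+4\eta_j$ from $u$, so Lemma~\ref{lm:stations}(b) gives $y_2$ with
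\[
d(b_2,y_2)+d(y_2,y_1)+d(y_1,v)\le d(b_2,v)+5\eta_j .
\]
By (S), a shortest path from $x_2$ to $y_2$ contains a vertex $p$ in the bag of the deepest common centroid ancestor of the nodes of their stations. Its length is at most $d(x_2,a_2)+d(a_2,b_2)+d(b_2,y_2)$, which proves~\eqref{eq:good}. All five vertices are within distance $2\alpha_j$ from $u$. By (H), $p$ lies on a dipath of that bag, and all five heights are at most $2\alpha_j$.
\end{proof}

\subsection{Answering a query}\label{sec:query}

Both queries process every listed route and return the smallest result, or $\infty$ if there is none.

\paragraph{Locate.} For $j\in[s]$, let $x_1^j$ be the first hub $x\in A_1$ with $d(u,x)\le2\alpha_j$ and $h(x)\le2\alpha_j$. Let $y_1^j$ be the last hub $y\in B_1$ with $d(y,v)\le2\alpha_j$ and $h(y)\le2\alpha_j$. Use dummies if they do not exist. Put
\[
x_2^j=\nxt_{A_2}(x_1^j,4\alpha_j),\qquad y_2^j=\prv_{B_2}(y_1^j,4\alpha_j).
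\]
Micro-operations on the records of $\tau(u)$ and $\tau(v)$ compute these for all $j$ at once. The sequence $x_2^j$ is non-increasing and $y_2^j$ is non-decreasing. By Lemma~\ref{lm:tables}, we find in $O(1)$ time the least $j$ with
\begin{equation}\label{eq:test}
\nxt_Q(x_2^j,4\alpha_j)\le\prv_Q(y_2^j,4\alpha_j),
\end{equation}
and this is the result for the route.

If~\eqref{eq:test} holds, let $p'$ be its left side. The six reduced distances along $u,x_1^j,x_2^j,p',y_2^j,y_1^j,v$ are each at most $4\alpha_j$, so $d(u,v)\le24\alpha_j$. Conversely, let $d(u,v)\le\alpha_j$ and let the route be $j$-good. Then $x_1^j\le x_1$. Monotonicity gives $x_2^j\le x_2$ and $\nxt_Q(x_2^j,4\alpha_j)\le p$. Symmetrically, $p\le\prv_Q(y_2^j,4\alpha_j)$, so~\eqref{eq:test} holds.

\paragraph{Estimate.} Let $\nu=\eps'\alpha_j$, which is a multiple of $\eta_j$. In this paragraph, $\theta,\theta',\theta''$ range over the $O(1/\eps')$ multiples of $\nu$ in $[-16\alpha_j,16\alpha_j]$. We replace $\hat d(u,x)$ by $\up{d(u,x)}-\up{h(x)}+\eta_j$, and $\hat d(y,v)$ by $\up{h(y)}+\up{d(y,v)}$. An expression with an infinite term counts as $+\infty$. A finite one exceeds the true value by an amount in $[0,2\eta_j]$.

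Let $F_1(\theta)$ be the first hub of $A_1$ whose replaced value is at most $\theta$. Define
\[
F_2(\theta)=\min\{\nxt_{A_2}(F_1(\theta'),\theta''):\ \theta''\in\Theta_j,\ \theta'+\theta''\le\theta\},
\]
where an empty minimum is the dummy. Define $F_3$ from $F_2$ in the same way with $\nxt_Q$. Each function is a packed array of $O(1/\eps')$ ranks. To compute $F_2$ or $F_3$, go through the values $\theta'$. For each, read the $\poly(s)$ bits of $\nxt$ values of one hub, and update the whole array by one micro-operation. This takes $O(1/\eps')$ time, as does converting the ranks in $F_3$ to positions on $Q$. Compute $F_3'$ symmetrically from $v$, using last hubs, $\prv$ and maxima. The result is
\[
\min\{\theta+\theta':F_3(\theta)\le F_3'(\theta')\}.
\]
Since $F_3$ and $F_3'$ are monotone, one simultaneous scan finds it.

If $F_3(\theta)\le F_3'(\theta')$, then $p'=F_3(\theta)$ satisfies $\hat d(u,p')\le\theta$ and $\hat d(p',v)\le\theta'$. So the result is at least $d(u,v)$. Now let $d(u,v)\le\alpha_j$ and let the route be $j$-good. Take its six reduced distances, replace the outer two as above, and round all six up to multiples of $\nu$. The inner four then lie in $\Theta_j$, and all six lie in $[-2\alpha_j,5\alpha_j]$. Let $\theta$ be the sum of the first three and $\theta'$ the sum of the last three. By monotonicity, $F_3(\theta)\le p\le F_3'(\theta')$. The result is therefore at most $d(u,v)+10\eta_j+4\eta_j+6\nu\le d(u,v)+20\nu$.

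\subsection{Proof of Theorem~\ref{thm:window}}

Take an $r_1$-division of $G$ that refines an $r_2$-division. If $n<r_2$, the latter consists of $G$ alone. We use the structure above in two ways.
\begin{enumerate}[noitemsep]
\item If $n\ge r_2$, we build it for $H=G$ with these two divisions. Here $r=r_2\ge(s\log n)^c$.
\item For each piece $P$ of the $r_2$-division, we build it for $H=P$. The $r_1$-pieces inside $P$ serve as both the small and the large pieces. Here $\log m=O(\log w)$, so $r=r_1\ge(s\log m)^c$.
\end{enumerate}
Summing over the pieces gives $O(n)$ words for the base structures and $O(n/s)$ bits per window.

Let $\tau(u)\subseteq P(u)$ be the pieces of $G$ chosen for $u$. A query asks the first structure, if it exists, and also the second if $P(u)=P(v)$. If $\tau(u)=\tau(v)=\tau$, it also uses the record of $\tau$ to compute the least $j$ with $d_\tau(u,v)\le\alpha_j$ for \Locate, or $\up{d_\tau(u,v)}$ for \Estimate. It returns the smallest answer. Distances in subgraphs are at least those in $G$, so the first guarantee of each query holds.

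For the second guarantee, consider a shortest $u$-to-$v$ path in $G$. If it contains a boundary vertex of the $r_2$-division, then $(u,v)$ is far in the first structure. Otherwise, it lies in $P(u)=P(v)$. In that case, either $(u,v)$ is far in the second structure, or the path lies in $\tau(u)=\tau(v)$. \qed

\section{An Approximate Oracle with $(1+\eps)$ Stretch for Planar Digraphs}\label{sec:final}

We prove Theorem~\ref{thm:main}, in fact for all $\eps\ge w^{-\gamma}/2$. Scale the positive weights into $[1,N]$, so that every finite distance is $0$ or lies in $[1,nN]$.

First let $n<r_1$. If $\log(nN)\ge w^2$, the space bound allows a table of all distances. Otherwise, round each distance up to a floating-point number of $O(\log w)$ bits; the whole table then takes $O(1)$ words. From now on, $n\ge r_1$.

\paragraph{Construction and space.} Let $L=s^k$, with $k\ge1$ least such that $L-6\ge\log(nN)$. Split the interval $(-6,L-6]$ recursively into $s$ equal parts, down to intervals of length one. An interval $(a,a+s\Delta]$ that is split gets the window $\alpha_j=2^{a+j\Delta}$. There are $O(L/s)=O(\log(nN))$ windows, and we keep their structures from Theorem~\ref{thm:window} in one array. The total space is $O(n)$ words plus $O(n\log(nN)/s)$ bits, as claimed. All steps of the construction are explicit and take polynomial time.

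\paragraph{Answering a query.} Call \Locate\ at the root. If it returns $\infty$, then $v$ is not reachable from $u$. Otherwise, descend the tree of intervals. At each interval, move to the $i$th child, where $i$ is the answer of \Locate\ there; below the root, treat $\infty$ as $s$. By induction, the current interval $(a,b]$ satisfies
\[
d_G(u,v)\le24\cdot2^b,\qquad\text{and}\qquad d_G(u,v)>2^a\ \text{ unless }a=-6 .
\]
Indeed, a finite answer $i$ gives $d_G(u,v)\le24\alpha_i$, and an infinite answer leaves $b$ unchanged. Moving to a child $i>1$ implies $d_G(u,v)>\alpha_{i-1}$, and moving to the first child leaves $a$ unchanged.

After $k=O(1+\log\log(nN)/\log w)$ steps, $b=a+1$. If $a=-6$, then $d_G(u,v)<1$ and we return $0$. Otherwise, $2^a<d_G(u,v)\le\alpha$, where $\alpha=\min(2^{a+6},2^{L-6})$. The scale $\alpha$ occurs in a window with $\Delta=1$. We call \Estimate\ there, with $\eps'$ the largest power of two that is at most $\eps/2^{11}$. By the choice of $s$, we have $\eps'\ge1/s$. The call takes $O(1/\eps)$ time, and its error is at most $22\eps'2^{a+6}\le\eps\,d_G(u,v)$. This proves Theorem~\ref{thm:main}. \qed

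\section{An Approximate Oracle for Undirected Planar Graphs}\label{sec:undirected}

We prove Theorem~\ref{thm:undirected}. Let $\eps=w^{-\gamma}$, and view each edge as two opposite arcs.

\subsection{Removing the dependence on $\eps$}

It suffices to run \Estimate\ in $O(1)$ time. We use evenly spaced portals, as in~\cite{KST13,LW21}. For each integer $k\in[0,2s]$, call the first vertex of a dipath with $\lfloor h/\eta_j\rfloor=k$, if any, its $k$th \emph{$j$-portal}. Since the graph is undirected, every vertex of height at most $2\alpha_j$ is within distance $\eta_j$ of a $j$-portal. The portals of a station are those of its dipath.

For each $j$, we add two kinds of distances, rounded by $\up{\cdot}$. Each hub of a small piece stores its distances to the $j$-portals of the parents of its station. Each station of a large piece stores the distances between its own $j$-portals and those of every dipath of every centroid ancestor of its node. This changes only the constant $c_0$ in the space analysis.

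For a route, minimize the left side of~\eqref{eq:good}, with rounded distances, over all hubs $x_1,y_1$ and all $j$-portals $x_2,p,y_2$. The data involved have $\poly(s)$ bits, so this is one micro-operation. The result is at least $d(u,v)$. On a $j$-good route with $d(u,v)\le\alpha_j$, moving three vertices to portals costs at most $6\eta_j$, and rounding costs at most $6\eta_j$. The total error is at most $22\eta_j$, as Theorem~\ref{thm:window} requires.

By Section~\ref{sec:final}, every undirected planar graph with $n'\le n$ vertices and $\log N=O(w)$ now has a $(1+\eps/2)$-approximate oracle with $O(n')$ space and $O(1)$ query time.

\subsection{Removing the spread assumption}

We use the contraction technique of~\cite{KST13,LW21}. As there, a weight or a reported distance occupies $O(1)$ words. Contract all edges of weight zero, and treat each connected component separately.

Let $M=nw$. For an integer $t$, let $\mathcal C_t$ be the partition of the vertices into the components formed by edges of weight at most $M^t$. Obtain $G_t$ by deleting all edges heavier than $M^{t+1}$, contracting the parts of $\mathcal C_{t-2}$, and discarding loops and isolated vertices. The weights of $G_t$ lie in $(M^{t-2},M^{t+1}]$, so each edge survives in at most three of these graphs. Their total size is $O(n)$, and $\log M^3=O(w)$. We build the oracle above for every non-empty $G_t$.

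The distinct parts of all the $\mathcal C_t$ form a tree with $O(n)$ nodes under inclusion. Label each internal node by the least $t$ for which it belongs to $\mathcal C_t$. Store lowest common ancestor and level ancestor structures for this tree~\cite{BF00,BF04}. A node can be a vertex of $G_t$ only if the label of its parent is $t-1$, $t$ or $t+1$. It stores its names in these at most three graphs.

For a query $u\ne v$, let $t$ be the label of their lowest common ancestor. Then $M^{t-1}<d_G(u,v)\le nM^t\le M^{t+1}$. The parts $U,V\in\mathcal C_{t-2}$ containing $u,v$ are at most two tree edges below that ancestor, so we find them in $O(1)$ time. A shortest $u$-to-$v$ path uses no deleted edge. Conversely, a simple path of $G_t$ lifts to $G$ by adding fewer than $n$ edges of weight at most $M^{t-2}$. Hence
\[
d_{G_t}(U,V)\le d_G(u,v)\le d_{G_t}(U,V)+nM^{t-2}.
\]
We return the answer of the oracle for $G_t$ plus the stored value $nM^{t-2}$. As $nM^{t-2}<d_G(u,v)/w\le\eps\,d_G(u,v)/2$, this is a $(1+\eps)$-approximation. \qed

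\end{document}
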